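\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{choice}[theorem]{Choice}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mfld}{\mathcal{M}\mathrm{fld}}
\newcommand{\disk}{\mathcal{D}\mathrm{isk}}
\newcommand{\conf}{\mathcal{C}\mathrm{onf}}
\newcommand{\spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\un}{\underline}
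\newcommand{\del}{\partial}
\DeclareMathOperator{\emb}{Emb}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Spaces with configurations are manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tanaka showed that compact smooth manifolds and codimension zero embeddings become finite spaces over $BO$ once manifolds are thickened infinitely often. We prove a version of this theorem in each fixed dimension $d$. Call a presheaf on disjoint unions of $d$-disks a \emph{configuration system} if filling in a puncture always attaches a $d$-cell. For $k\le d-3$, the $\infty$-category of compact $d$-manifolds of handle dimension at most $k$ is equivalent to that of configuration systems on finite complexes of dimension at most $k$. The bound on $k$ is optimal for every $d\geq 3$. Full faithfulness is due to Goodwillie, Klein and Weiss; what is new is that every such system comes from a manifold. Configurations of at most $r$ points suffice for this when $(r+1)k\le r(d-2)+2$. Tanaka's theorem is the case $r=1$, $d\to\infty$.
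\end{abstract}

\tableofcontents

\section{Introduction}

Manifolds are smooth unless we say otherwise, and $d$ is an integer with $d\ge 3$.

Let $\mfld_d$ be the $\infty$-category of compact $d$-manifolds and embeddings, with no condition imposed along the boundary. Its invertible morphisms are called isotopy equivalences. Tanaka~\cite{tanaka} proved that the stable tangent bundle induces an equivalence
\begin{equation}\label{eq.tanaka}
\colim\Big(\cdots\to\mfld_d\xrightarrow{-\times[-1,1]}\mfld_{d+1}\to\cdots\Big)\xrightarrow{\ \simeq\ }\spc^{\mathrm{finite}}_{/BO}.
\end{equation}
Our aim is a homotopy-theoretic model for manifolds \emph{before} passing to the colimit.

The tangent bundle records the positions of a single disk in a manifold. In a fixed dimension we must record several disks at once. For $1\le r\le\infty$, let $\disk_{d,r}\subset\mfld_d$ be the full subcategory of finite disjoint unions of at most $r$ disks. A manifold $M$ gives a presheaf $E_M=\emb(-,M)$ on it. An arbitrary presheaf $F$ with $F(\emptyset)\simeq *$ has an underlying space $|F|=F(D^d)_{hO(d)}$. Moreover, a configuration of fewer than $r$ disks in $F$ has a complement, namely the space of positions for one more point. We call $F$ a \emph{configuration system of order $r$} if it obeys one axiom:
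\begin{center}
\emph{Forgetting a point of a configuration attaches a $d$-cell to the complement,\\ along the link of that point.}
\end{center}
See Definition~\ref{def.system}. For $r=1$ the axiom is vacuous, and a system is just a space over $BO(d)$.

Let $\conf_{d,r}^{\le k}$ be the full subcategory of presheaves spanned by the systems of order $r$ for which $|F|$ is equivalent to a finite CW complex of dimension $\le k$. Let $\mfld_d^{\le k}\subset\mfld_d$ be spanned by the manifolds of handle dimension $\le k$, meaning those built from handles of index $\le k$. The assignment $M\mapsto E_M$ is a functor
\begin{equation}\label{eq.main}
\mfld_d^{\le k}\to\conf_{d,r}^{\le k}.
\end{equation}

\begin{theorem}\label{thm.main}
Let $r=\infty$ and $k\ge0$. Then \eqref{eq.main} is an equivalence if and only if $k\le d-3$.
\end{theorem}

Every compact manifold enters this range after three thickenings. The counterexample for $k=d-2$ is a twice-thickened sphere, and it rules out any model in which homotopy equivalences become invertible (Proposition~\ref{prop.sharp}).

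The next theorem interpolates between \eqref{eq.tanaka} and Theorem~\ref{thm.main}. Put
\[
\lambda(r,k):=r(d-2)+1-(r+1)k .
\]

\begin{theorem}\label{thm.finite}
Let $0\le k\le d-3$ and $1\le r<\infty$.
\begin{enumerate}[(a)]
\item The functor \eqref{eq.main} is $\lambda(r,k)$-connected on mapping spaces.
\item If $\lambda(r,k)\ge-1$, it is essentially surjective.
\item If $\lambda(r,k)\ge0$, it is bijective on equivalence classes of objects.
\end{enumerate}
\end{theorem}

Setting $r=1$ and letting $d$ grow recovers \eqref{eq.tanaka}; see Section~\ref{sec.stable}. At the other extreme, $\lambda(r,d-3)=r-d+4$. So systems of order $\max(1,d-4)$ already classify manifolds, up to isotopy equivalence, in the whole range $k \le d-3$.

\begin{remark}[Precedents]
Theorem~\ref{thm.finite}(a), and with it the full faithfulness in Theorem~\ref{thm.main}, is the convergence theorem of Goodwillie, Klein and Weiss~\cite{weiss,GW,GK}, in the presheaf formulation of Boavida de Brito and Weiss~\cite{BW}. Krannich and Kupers have extended convergence to further manifolds, and have described how presheaves of order $r+1$ are built from those of order $r$~\cite{KKoperadic}. Convergence is a statement about maps between manifolds that are given in advance. Our contribution is to construct the manifold, and so to identify the essential image. To our knowledge this is new for every $r\ge2$.

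For $r=1$, parts (b) and (c) apply when $d\ge 2k$ and $d\ge 2k+1$ respectively. They go back to the work of Mazur~\cite{mazur} and Wall~\cite{wall} on stable thickenings. Wall and Aouina~\cite{aouina} also study thickenings in the metastable range, by comparing dimension $d$ with dimension $d+1$.
\end{remark}

\begin{corollary}\label{cor.criterion}
Let $K$ be a finite complex of dimension $k\le d-3$, with a vector bundle $\xi$ of rank $d$. Then $(K,\xi)$ is equivalent to a $d$-manifold with its tangent bundle if and only if it underlies a configuration system of order
\[
\max\Big(1,\Big\lceil\frac{k-2}{d-k-2}\Big\rceil\Big).
\]
Any such system extends to a system of infinite order.
\end{corollary}

The geometric content of these results is an embedding theorem whose target need not be a manifold. It places no finiteness or dimension hypothesis on $F$.

\begin{theorem}\label{thm.embedding}
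Let $0\le k\le d-3$, and let $F$ be a configuration system of order $r$, where $r=\infty$ or $\lambda(r,k)\ge-1$. Let $K$ be a finite CW complex of dimension $\le k$, and let $f:K\to|F|$ be $\max(1,2k-d+1)$-connected. Then there are a compact $d$-manifold $M$ with one $i$-handle for each $i$-cell of $K$, a homotopy equivalence $K\simeq M$, and a map of presheaves $E_M\to F$ inducing $f$ up to homotopy.
\end{theorem}

When $F$ comes from a manifold, this is a form of Wall's embedding theorem~\cite{wall}, with the same number $2k-d+1$. Like Wall, we realize one cell at a time. In a manifold that step is an application of Hudson's embedding theorem~\cite{hudson}, which one proves by putting a disk in general position and removing its double points. In a presheaf there is no general position, so we need another argument.

Here is a sketch. A $j$-handle is the union of a central ball and a family of radial legs indexed by $S^{j-1}$. We fix the ball, allow the feet of the legs to move in the boundary of the manifold built so far, and run manifold calculus on $S^{j-1}$. This reduces the problem to a connectivity estimate for finitely many legs. The axiom lets us compare legs in $F$ with legs in an honest collar, where the estimate can be proved geometrically.

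\subsection{Motivations and limitations}

Much recent work studies a manifold $M$ through the presheaf $E_M$; see~\cite{KKdisc} and the survey~\cite{kupers}. To use presheaves as a source of manifolds, one has to know which ones occur. Theorem~\ref{thm.main} says that in handle codimension at least three, the evident necessary condition is sufficient.

We leave two matters open. First, the inequality in Theorem~\ref{thm.finite}(b) is sharp for $r=1$, because $(S^1\vee S^1)^k$ is not homotopy equivalent to a manifold of dimension less than $2k$~\cite{BKK}. We do not know whether it is sharp for $r\ge2$. Second, we do not treat PL or topological manifolds. Our proof uses the smooth disjunction theorems of~\cite{GK}; compare~\cite[Problem~4.3]{kupers}.

\subsection{Convention: spaces, connectivity and corners}

Limits, colimits and fibers of spaces are homotopy limits, colimits and fibers. A map is $m$-connected if all its fibers are $(m-1)$-connected. Thus $0$-connected means surjective on $\pi_0$, and the condition is empty for $m<0$. Compact manifolds may have corners, including those created by attaching handles. Rounding them does not change the homotopy types of embedding spaces, and we do so without comment.

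\section{From smooth manifolds to configuration systems}

\subsection{Preliminaries on cubes and handles}

An $n$-cube is a contravariant functor $S\mapsto X_S$ from subsets of $\un n=\{1,\dots,n\}$ to spaces. Its initial vertex is $X_{\un n}$. It is \emph{$m$-cartesian} if $X_{\un n}\to\lim_{S\ne\un n}X_S$ is $m$-connected, and \emph{cartesian} if this map is an equivalence. It is \emph{strongly cocartesian} if all its two-dimensional faces are pushouts. We regard a map of $n$-cubes as an $(n+1)$-cube.

\begin{remark}[Standard facts]
Let $X\to Y\to Z$ be maps of cubes. The first four statements below are \cite[1.6, 1.8, 1.18, 2.3]{calc2}.
\begin{enumerate}
\item[(C1)] If $Y$ and $X\to Y$ are $m$-cartesian, so is $X$. If $X$ is $m$-cartesian and $Y$ is $(m+1)$-cartesian, then $X\to Y$ is $m$-cartesian.
\item[(C2)] If $X\to Z$ is $m$-cartesian and $Y\to Z$ is $(m+1)$-cartesian, then $X\to Y$ is $m$-cartesian.
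\item[(C3)] $X\to Y$ is $m$-cartesian if and only if the cube of fibers over each point of the initial vertex of $Y$ is $m$-cartesian. When $Y$ is cartesian (for instance, constant in one direction), these conditions are equivalent by (C1) to $X$ being $m$-cartesian.
\item[(C4)] (Higher Blakers--Massey theorem.) A strongly cocartesian cube whose edges out of the initial vertex are $m_i$-connected, with $m_i\ge1$, is $(1+\sum_i(m_i-1))$-cartesian.
\item[(C5)] Let $A'\to B'$ be the pushout of a map of spaces $A\to B$ along a $2$-connected map $A\to A'$. If $A'\to B'$ is $m$-connected, so is $A\to B$.
\end{enumerate}
For (C5), note that the two maps agree on fundamental groupoids and have the same relative homology with local coefficients. Now apply the relative Hurewicz theorem.
\end{remark}

\begin{lemma}\label{lem.transfer}
Let $X\to Y$ be an $(m-1)$-cartesian map of $n$-cubes, where $m,n\ge1$ and $X$ is $m$-cartesian. Suppose that for each $T\subsetneq\un n$, the restriction of $X\to Y$ to the subsets of $T$ is $0$-cartesian. Then $Y$ is $m$-cartesian.
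\end{lemma}

\begin{proof}
Write $\del X=\lim_{S\ne\un n}X_S$. A point of $\del Y$ is a coherent family of points $y_T\in Y_T$ for $T\ne\un n$. We may lift it to $\del X$ one subset at a time, in order of cardinality, because the lift over $T$ exists by the $0$-cartesian hypothesis. Hence every fiber of $Y_{\un n}\to\del Y$ receives an $(m-1)$-connected map from a fiber of $X_{\un n}\to\del X$. The latter fiber is $(m-1)$-connected, so the former is too.
\end{proof}

\begin{defn}[Handle cubes]
An \emph{isotopy functor} on a manifold $V$ is a contravariant functor $G$, from the poset of compact codimension zero submanifolds of $V$ to spaces, that inverts isotopy equivalences. If $h_1,\dots,h_n\subset V$ are disjoint handles attached to $P_0\subset V$, of indices $p_1,\dots,p_n$ and with $n\ge1$, we call
\[
S\mapsto G(P_0\cup h_S),\qquad h_S=\bigcup_{i\in S}h_i,
\]
a \emph{handle cube of size $n$}. It is a \emph{disk cube} if $P_0=\emptyset$, so that all $p_i=0$. It is a \emph{$q$-handle cube} if $P_0$ has handle dimension $\le q$ and all $p_i\le q$. In that case its \emph{slack} is
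\[
\sigma=\sum_{i=1}^n(q-p_i).
\]
The handle cubes of a map $G\to G'$ are the corresponding maps of cubes. We use the same words for presheaves on $\mfld_d$, which restrict to isotopy functors on every $d$-manifold.
\end{defn}

The one deep input to our proof is the following.

\begin{theorem}[Goodwillie--Klein {\cite[Theorems C and E]{GK}}]\label{thm.GK}\leavevmode
\begin{enumerate}[(a)]
\item Let $N$ and $V$ be $m$-manifolds. A handle cube of $\emb(-,N)$ on $V$, of size $n\ge2$ and with all $p_i\le m-3$, is $\big(3-m+\sum_i(m-p_i-2)\big)$-cartesian.
\item Let $W$ be a $d$-manifold with $d\ge4$. Let $Q_1,\dots,Q_s$ be disjoint tubular neighborhoods of neatly embedded arcs, and fix two distinct points of $\del W$ outside them. The map of $s$-cubes
\[
\{\text{neat arcs in $W\setminus Q_T$ joining the two points}\}\to\{\text{paths in $W\setminus Q_T$ joining the two points}\}
\]
is $(s+1)(d-3)$-cartesian. (For $s=0$ this is general position.)
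\end{enumerate}
\end{theorem}

Suppose $m=d$, $q\le d-3$ and $n>s\ge1$. For a $q$-handle cube, the number in (a) is
\begin{equation}\label{eq.GK}
3-d+n(d-2-q)+\sigma\ \ge\ \lambda(s,q)+\sigma .
\end{equation}

The next lemma packages the handle-splitting induction of~\cite{BLR,GW,GK}.

\begin{lemma}[From disks to handles]\label{lem.handles}
Let $\eta:G\to G'$ be a map of isotopy functors on $V$. Fix integers $q\ge0$, $a$ and $n_0$. Suppose that a $q$-handle cube of $\eta$ is $(a+\sigma)$-cartesian whenever it is a disk cube or has size $\ge n_0$. Then every $q$-handle cube of $\eta$ is $(a+\sigma)$-cartesian.

If moreover $\eta(\emptyset)$ is an equivalence, then $\eta(P)$ is $a$-connected for every $P$ of handle dimension $\le q$.
\end{lemma}

\begin{proof}
We use descending induction on the size $n$, and for fixed $n$, ascending induction on $\sum p_i$.

Suppose all $p_i=0$. We induct further on the number of handles of $P_0$, starting from a disk cube. If $P_0=P_0'\cup h$, then the map of cubes $\eta(P_0\cup h_S)\to\eta(P_0'\cup h_S)$ is a $q$-handle cube of size $n+1$ and slack $\ge\sigma$. It and its target are $(a+\sigma)$-cartesian by induction, so its source is too, by (C1).

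Suppose instead that $p=p_1>0$. Cut the core of $h_1$ along two parallel hyperplanes, so that $h_1=h_-\cup h_0\cup h_+$. Then $h_0$ is a $(p-1)$-handle attached to $P_0$, and $h_\pm$ are disjoint $p$-handles attached to $P_0\cup h_0$. The inclusions $P_0\subset P_0\cup h_0\cup h_\pm$ are isotopy equivalences. Write $X(Q)$ for the cube $S\mapsto\eta(Q\cup h_S)$, where $S\subset\{2,\dots,n\}$, and consider
\[
\xymatrix{
X(P_0\cup h_1)\ar[r]\ar[d]&X(P_0\cup h_0\cup h_+)\ar[d]\ar[dr]^{\simeq}\\
X(P_0\cup h_0\cup h_-)\ar[r]&X(P_0\cup h_0)\ar[r]&X(P_0).
}
\]
The second map in the bottom row is a handle cube of slack $\sigma+1$, so is $(a+\sigma+1)$-cartesian by induction. The bottom composite is an equivalence, so the first map in that row is $(a+\sigma)$-cartesian by (C2). The square is a $q$-handle cube of size $n+1$ and slack $\ge\sigma$. By (C1) the top map is $(a+\sigma)$-cartesian, and it is equivalent to the cube we wished to estimate.

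For the last assertion, build $P$ one handle at a time and apply (C1) to the cubes of size one.
\end{proof}

\subsection{Defining configuration systems}

\begin{notation}[$|F|$ and $C_F$]
Write $D=D^d$, and $D_S=S\times D$ for a finite set $S$. Let $F$ be a presheaf of spaces on $\disk_{d,r}$ with $F(\emptyset)\simeq*$. Its underlying space $|F|=F(D)_{hO(d)}$ comes with a map to $BO(d)$. For $e\in F(D_S)$ with $|S|<r$, the \emph{complement} of $e$ is
\[
C_F(e):=\fib_e\big(F(D_S\sqcup D)\to F(D_S)\big)_{hO(d)},
\]
where $O(d)$ acts on the extra disk. We write $e_T$ for the restriction of $e$ to $D_T$ when $T\subset S$. Then $T\mapsto C_F(e_T)$ is a cube with terminal vertex $|F|$.
\end{notation}

If $F=E_M$, evaluation at the center of $D$ identifies $|F|$ with $M$, naturally in $M$. By isotopy extension it also identifies $C_F(e)$ with $M\setminus e(S\times 0)$.

\begin{construction}[The link of a point]
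By the Yoneda lemma, a point $e\in F(D_S)$ is a map $E_{D_S}\to F$. Let $u:D_S\to D_S$ shrink each disk by half. Rescaling joins $u$ to the identity, and so joins the image of $u$ in $F(D_S)$ to $e$. We obtain a map of cubes
\[
D_S\setminus(T\times0)\simeq C_{E_{D_S}}(u_T)\to C_F(e_T).
\]
For $i\in T$, restricting to the $i$th disk gives a commutative square
\begin{equation}\label{eq.axiom}
\vcenter{\xymatrix{
D\setminus0\ar[r]\ar[d]&C_F(e_T)\ar[d]\\
D\ar[r]&C_F(e_{T\setminus i}).
}}
\end{equation}
This square depends only on $e_T$ and $i$. It is natural in $F$, and in the subset $T$ containing $i$.
\end{construction}

\begin{defn}\label{def.system}
A \emph{configuration system of order $r$} is a presheaf $F$ on $\disk_{d,r}$ such that $F(\emptyset)\simeq *$, and such that \eqref{eq.axiom} is a pushout for all $T$ with $|T|<r$, all $e_T\in F(D_T)$ and all $i\in T$.
\end{defn}

\begin{example}
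For every $d$-manifold $M$, compact or not, $E_M$ is a configuration system: the square \eqref{eq.axiom} glues a disk over one puncture of $M\setminus e(T\times0)$. This defines the functor \eqref{eq.main}. Since $\emb(D,D)\simeq O(d)$, the functor $F\mapsto|F|$ identifies systems of order one with spaces over $BO(d)$.
\end{example}

The axiom is what is needed to run the usual Blakers--Massey estimate for configuration spaces, as in~\cite{GW}.

\begin{lemma}\label{lem.disks}
Let $F$ and $F'$ be configuration systems of order $r$, and let $n\le r$ be finite.
\begin{enumerate}[(a)]
\item If $n\ge2$, the $n$-cube $S\mapsto F(D_S)$ is $(1+(n-1)(d-2))$-cartesian.
\item Let $g:F'\to F$ be a map with $|g|$ being $c$-connected, where $1\le c\le\infty$. If $n\ge1$, the map of $n$-cubes $F'(D_S)\to F(D_S)$ is $(c+(n-1)(d-2))$-cartesian.
\item If $|g|$ is an equivalence, so is $g$.
\end{enumerate}
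\end{lemma}

\begin{proof}
(a) View the cube as the map of $(n-1)$-cubes $F(D_T\sqcup D)\to F(D_T)$, where $T\subset\un{n-1}$. The cube of fibers over $e\in F(D_{\un{n-1}})$ is also the cube of fibers of $C_F(e_T)\to BO(d)$. By (C3), it suffices to estimate the cube $T\mapsto C_F(e_T)$. Its edges in the $i$th direction are, compatibly, pushouts of $D\setminus0\to D$. So they are $(d-1)$-connected, and the cube is strongly cocartesian by the pasting law for pushouts. Now apply (C4).

(b) In the same way, it suffices to estimate the $n$-cube $C_{F'}(e_T)\to C_F(ge_T)$ for each $e\in F'(D_{\un{n-1}})$. This cube is strongly cocartesian because \eqref{eq.axiom} is natural in $F$. The edge $C_{F'}(e)\to C_F(ge)$ is $c$-connected by (C5), and the other $n-1$ edges out of the initial vertex are $(d-1)$-connected. Apply (C4) again.

(c) This follows from (b) with $c=\infty$, by induction on the number of disks.
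\end{proof}

\subsection{Evaluating a system on a manifold}

\begin{notation}[$F(P)$ and $T_sF(P)$]
Let $F$ be a system of order $r$. We extend it to a presheaf on $\mfld_d$ by
\[
F(P):=\map(E_P,F).
\]
Passing to underlying spaces gives a natural map $F(P)\to\map(P,|F|)$, written $e\mapsto|e|$. For $s\le r$, let $T_sF(P)$ be the space of maps between the restrictions of $E_P$ and $F$ to $\disk_{d,s}$. Thus $T_rF=F$ and $T_1F(P)\simeq\map_{/BO(d)}(P,|F|)$. If $r=\infty$, then $F(P)\simeq\lim_sT_sF(P)$.
\end{notation}

\begin{remark}\label{rem.polynomial}
Every handle cube of $T_sF$ of size $n>s$ is cartesian~\cite{weiss,BW}. Indeed, a configuration of at most $s$ points misses the cocore of at least one handle. This gives an open cover of each framed configuration space, and shows that $E_{P_0\cup h_{\un n}}\simeq\colim_{S\ne\un n}E_{P_0\cup h_S}$ on $\disk_{d,s}$. Similarly, for any space $X$, the handle cubes of $\map(-,X)$ of size $\ge2$ are cartesian.
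\end{remark}

\begin{prop}\label{prop.tower}
Let $P$ be a compact $d$-manifold of handle dimension $\le k$, where $k\le d-3$, and let $1\le s<\infty$.
\begin{enumerate}[(a)]
\item For a system $F$ of order $>s$, the map $T_{s+1}F(P)\to T_sF(P)$ is $\lambda(s,k)$-connected.
\item (Goodwillie--Klein--Weiss.) For a $d$-manifold $N$, the map $\emb(P,N)\to T_sE_N(P)$ is $\lambda(s,k)$-connected, and $\emb(P,N)\to T_\infty E_N(P)$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem.handles} with $q=k$ and $a=\lambda(s,k)$. In both parts the map is an equivalence on at most $s$ disks, so its disk cubes of size $\le s$ are cartesian. In both parts the handle cubes of the target of size $>s$ are cartesian. By (C1) it remains to estimate cubes of the source.

In (a), the disk cubes of size $s+1$ are $(1+s(d-2))$-cartesian by Lemma~\ref{lem.disks}(a), and this number is $a+(s+1)k$. All larger handle cubes are cartesian. In (b), use \eqref{eq.GK}. The last assertion follows because $\lambda(s,k)$ is strictly increasing in $s$.
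\end{proof}

\section{Attaching a handle inside a configuration system}

\begin{setup}\label{setup}
In this section $F$ is a configuration system of finite order $r$, and $j$ is an integer with
\[
2\le j\le d-3,\qquad\lambda(r,j)\ge-1 .
\]
We fix a compact $d$-manifold $M$ of handle dimension $\le j$ and a point $e\in F(M)$. We assume that $|e|:M\to|F|$ is $c$-connected, where $c=\max(1,2j-d+1)$. Finally, we fix a commutative square of spaces
\begin{equation}\label{eq.cell}
\vcenter{\xymatrix{
S^{j-1}\ar[r]\ar[d]&M\ar[d]^{|e|}\\
D^j\ar[r]&|F|.
}}
\end{equation}
\end{setup}

\begin{prop}\label{prop.attach}
There is an embedding $\varphi:S^{j-1}\times D^{d-j}\to\del M$, and an extension of $e$ to a point of $F\big(M\cup_\varphi (D^j\times D^{d-j})\big)$, such that the square defined by the core of the handle is homotopic to \eqref{eq.cell}.
\end{prop}

\subsection{The space of partial handles}

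\begin{notation}[$B$, $A(U)$ and $M_\varphi$]
Let $B=\frac12D^j\times D^{d-j}$, and let $b$ be its center. For a compact codimension zero submanifold $U\subset S^{j-1}$, we use polar coordinates to define the partial handle
\[
H_U:=B\cup\big(U\times[\tfrac12,1]\times D^{d-j}\big)\subset D^j\times D^{d-j}.
\]
Its space of attaching maps is
\[
A(U):=\emb(U\times D^{d-j},\del M).
\]
For $\varphi\in A(U)$ put $M_\varphi:=M\cup_\varphi H_U$, smoothed using the radial coordinate and a fixed collar of $\del M$. For $U'\subset U$ we write $\varphi|U'$ for the restriction of $\varphi$.
\end{notation}

If $U=\emptyset$ then $M_\varphi=M\sqcup B$. If $U=S^{j-1}$ then $M_\varphi$ is $M$ with a $j$-handle attached. Attaching a $p$-handle to $U$ attaches a $(p+1)$-handle to $M_\varphi$. In particular, when $U$ is a union of $n$ disjoint disks, $M_\varphi$ is obtained from $M\sqcup B$ by attaching $n$ handles of index one. We call these the \emph{legs}.

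\begin{choice}[$N$]
Let $N$ be $M$ with an external collar attached. Since $M\subset N$ is an isotopy equivalence, we may regard $e$ as a point of $F(N)$. Each component of $M$ has non-empty boundary, as $j<d$. So we can embed $B$ in the interior of the collar, in the component of $N$ that receives the sphere in \eqref{eq.cell}. From now on $M\sqcup B\subset N$.
\end{choice}

\begin{construction}[$Z_G$]
Model $A(U)$ by its smooth simplices. Over each simplex the manifolds $M_\varphi$ form a smooth bundle, by isotopy extension. This bundle contains the trivial bundle with fiber $M\sqcup B$, and the inclusions $M_{\varphi|U'}\subset M_\varphi$ are strictly compatible. Hence $(U,\varphi)\mapsto M_\varphi$ is a functor from the $\infty$-category of elements of $A$ to manifolds under $M\sqcup B$. (Formally, the simplicial presheaves $P\mapsto\{(\varphi,P\hookrightarrow M_\varphi)\}$ fiber over $A(U)$ with representable fibers, and one uses the Yoneda embedding.)

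Let $G$ be a presheaf on $\mfld_d$ with a chosen point of $G(N)$, and hence of $G(M\sqcup B)$. Define
\[
Z_G(U):=\colim_{\varphi\in A(U)}\ \fib\big(G(M_\varphi)\to G(M\sqcup B)\big).
\]
In other words, $Z_G(U)$ is the space over $A(U)$ whose fiber at $\varphi$ consists of the extensions of the chosen point to $M_\varphi$. It is contravariant in $U$, and $Z_G(\emptyset)\simeq*$. The construction $G\mapsto Z_G$ preserves pullbacks, since it does so on each fiber.
\end{construction}

We will apply this construction to the three presheaves
\begin{equation}\label{eq.three}
\emb(-,N)\ \longrightarrow\ \widehat F:=F\times_{\map(-,|F|)}\map(-,N)\ \longrightarrow\ F,
\end{equation}
pointed by $\id_N$, $(e,\id_N)$ and $e$. We abbreviate $Z_{\emb(-,N)}$ to $Z_N$.

\begin{remark}\label{rem.isotopy}
$Z_F$ is an isotopy functor on $S^{j-1}$. Indeed, if $U'\subset U$ is an isotopy equivalence, then $A(U)\to A(U')$ is an equivalence. Each inclusion $M_{\varphi|U'}\subset M_\varphi$ is a homotopy equivalence, so it induces an equivalence of configuration systems by Lemma~\ref{lem.disks}(c), and is inverted by $F$.
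\end{remark}

\begin{construction}[$\Phi$ and $\theta$]\label{con.theta}
Given a map of spaces $g:N\to X$, let $\Phi_g$ be the fiber of $g|_M:M\to X$ over $g(b)$. Up to homotopy, $M_\varphi$ is obtained from $M\sqcup\{b\}$ by attaching a cylinder on $U$, with one end collapsed to $b$ and the other glued along $\varphi|_{U\times0}$. Therefore, naturally in $U$ and $g$,
\begin{equation}\label{eq.linear}
Z_{\map(-,X)}(U)\simeq A(U)\times_{\map(U,M)}\map(U,\Phi_g).
\end{equation}
Put $\Phi:=\Phi_{|e|}$. This space is connected, since $c\ge1$. The map $F\to\map(-,|F|)$ now gives a map of isotopy functors
\[
\theta:Z_F(U)\to\map(U,\Phi).
\]
The space $\Phi_{\id_N}$ is contractible, and provides a base point of $\Phi$. Applying $G\mapsto Z_G$ to the pullback in \eqref{eq.three} and using \eqref{eq.linear}, we find a natural fiber sequence over the constant map:
\begin{equation}\label{eq.fiber}
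Z_{\widehat F}(U)\to Z_F(U)\xrightarrow{\ \theta\ }\map(U,\Phi).
\end{equation}
\end{construction}

\subsection{Reduction to finitely many legs}

The estimate we need is the following.

\begin{lemma}\label{lem.legs}
For every $n\ge1$, the disk cubes of $Z_{\widehat F}$ of size $n$ are $n(j-1)$-cartesian.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop.attach}, assuming Lemma~\ref{lem.legs}]
After a homotopy of \eqref{eq.cell}, the center of $D^j$ is sent to $|e|(b)$. The square is then the same thing as a map $S^{j-1}\to\Phi$. So it is enough to show that $\theta$ is $0$-connected at $U=S^{j-1}$. We apply Lemma~\ref{lem.handles} with $V=S^{j-1}$, $q=j-1$ and $a=0$. Certainly $\theta(\emptyset)$ is an equivalence.

Let $U$ be a union of $n$ disjoint disks. Then $\map(U,\Phi)\simeq\Phi^n$ is connected, so in (C3) we need only consider fibers over the constant map. By \eqref{eq.fiber} and Lemma~\ref{lem.legs}, the disk cube of $\theta$ is $n(j-1)$-cartesian. This number is its slack.

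Now let $U_S=U_0\cup h_S$ define a $(j-1)$-handle cube of slack $\sigma$ and size $n\ge\max(r+1,d-4)$. The manifold $\del M$ has dimension $d-1$, and the handles $h_i\times D^{d-j}$ have index $p_i\le d-4$. By Theorem~\ref{thm.GK}(a), the cube $A(U_S)$ is $m$-cartesian for
\[
m=4-d+\sum_i(d-3-p_i)=4-d+n(d-2-j)+\sigma\ \ge\ \sigma .
\]
The inequality uses $j\le d-3$. For each $\varphi\in A(U_{\un n})$, the cube $F(M_{\varphi|U_S})$ is a handle cube of size $n>r$, so it is cartesian by Remark~\ref{rem.polynomial}. Its cube of fibers over $F(M\sqcup B)$ is then cartesian as well. By (C3) the map $Z_F(U_S)\to A(U_S)$ is cartesian, and by (C1) the cube $Z_F(U_S)$ is $\sigma$-cartesian. Since $\map(U_S,\Phi)$ is cartesian, the handle cube of $\theta$ is $\sigma$-cartesian. This verifies the hypotheses of Lemma~\ref{lem.handles}.
\end{proof}

\subsection{Legs in a collar}

If the feet of $n$ legs were held fixed, Theorem~\ref{thm.GK}(a) would only give an $(n-1)(d-3)$-cartesian cube. We gain a further $d-3$ by letting the feet move. A similar gain occurs in Goodwillie's disjunction lemma for concordance embeddings~\cite{thesis}.

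\begin{lemma}\label{lem.collar}
For every $n\ge1$, the disk cubes of $Z_N$ of size $n$ are $n(d-3)$-cartesian.
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_n\subset S^{j-1}$ be disjoint disks, and let $U_S=\bigcup_{i\in S}U_i$. Let $W=N\setminus\intr(M\sqcup B)$, a collar with a ball removed. By isotopy extension and uniqueness of collars, $Z_N(U_S)$ is equivalent to the space of disjoint embeddings in $W$ of the legs indexed by $S$. Here each leg has one end fixed in $\del B$ and the other end free in $\del M$, and it meets $\del W$ transversely and only in its ends.

Forgetting the last leg is a fibration $Z_N(U_{T\cup\{n\}})\to Z_N(U_T)$ for $T\subset\un{n-1}$. Fix an embedding of the first $n-1$ legs. Let $W_T$ be the complement in $W$ of the legs indexed by $T$, and let $\del_T=W_T\cap\del M$. The fiber at $T$ is the space of embeddings of the last leg in $W_T$. A parametrized tubular neighborhood of an arc, prescribed at one end only, is a contractible choice. So this fiber is equivalent to
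\[
L_T:=\{\text{neat arcs in $W_T$ from a fixed point $w\in\del B$ to any point of $\del_T$}\}.
\]
By (C3), we must show that the $(n-1)$-cube $L$ is $n(d-3)$-cartesian.

Let $L'_T$ be the corresponding space of paths, that is, the fiber of $\del_T\to W_T$ over $w$. Evaluation at the free end maps the $n$-cube $L\to L'$ to the cartesian cube $\id:\del_T\to\del_T$. The cubes of fibers are those of Theorem~\ref{thm.GK}(b) with $s=n-1$. Hence $L\to L'$ is $n(d-3)$-cartesian by (C3).

It remains to estimate $L'$. Putting back a leg glues $D^{d-1}\times[\frac12,1]$ to $W_T$ along $S^{d-2}\times[\frac12,1]$. It also glues the foot $D^{d-1}\times\{1\}$ to $\del_T$ along $S^{d-2}\times\{1\}$. Thus the \emph{same} $(d-1)$-cell is attached to both spaces, and the $n$-cube $\del_T\to W_T$ is strongly cocartesian. Its edges in the $T$-directions are $(d-2)$-connected. The map $\del M\to W$ is $(d-2)$-connected, because it becomes an equivalence when a $d$-cell is attached to $W$. By (C5), so is each map $\del_T\to W_T$.

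By (C4), this $n$-cube is $(1+n(d-3))$-cartesian. By (C3) the same holds for $L'$, and (C1) gives the claim for $L$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem.legs}}

\begin{lemma}\label{lem.compare}
Every $j$-handle cube of $\emb(-,N)\to\widehat F$ of slack $\sigma$ is $(\sigma-1)$-cartesian.
\end{lemma}

\begin{proof}
We check the hypotheses of Lemma~\ref{lem.handles} with $q=j$, $a=-1$ and $n_0=r+1$.

The map $\emb(D,N)\to\widehat F(D)\simeq F(D)\times_{|F|}N$ is a map of principal $O(d)$-fibrations over $N$, hence an equivalence. So the disk cubes of size one are cartesian.

Now let $n\ge2$. The map $\widehat F\to F$ is a pullback of $\map(-,N)\to\map(-,|F|)$, so its handle cubes of size $n$ are cartesian by Remark~\ref{rem.polynomial} and (C3). By (C2), it suffices to estimate the cubes of $\emb(-,N)\to F$. If $n\le r$, Lemma~\ref{lem.disks}(b) shows that the disk cubes are $m$-cartesian for
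\[
m=c+(n-1)(d-2)\ \ge\ (2j-d+1)+(d-2)+(n-2)j\ =\ nj-1\ =\ \sigma-1.
\]
If $n>r$, the handle cubes of $F$ are cartesian, and the $j$-handle cubes of $\emb(-,N)$ are $(\lambda(r,j)+\sigma)$-cartesian by \eqref{eq.GK}. Since $\lambda(r,j)\ge-1$, we conclude by (C1).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.legs}]
Let $U_1,\dots,U_n\subset S^{j-1}$ be disjoint disks, and let $\varphi\in A(U_{\un n})$. Since $M\sqcup B$ has handle dimension $\le j$ and the legs have index one,
\[
\emb(M_{\varphi|U_S},N)\to\widehat F(M_{\varphi|U_S})
\]
is a $j$-handle cube of slack $n(j-1)$. By Lemma~\ref{lem.compare} it is $(n(j-1)-1)$-cartesian. Restriction to $M\sqcup B$ maps it to a cube that is constant in $S$. By (C3), its cube of fibers over the inclusion $M\sqcup B\subset N$ is also $(n(j-1)-1)$-cartesian.

That cube is the cube of fibers over $\varphi$ of the projection from
\begin{equation}\label{eq.ZZ}
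Z_N(U_S)\to Z_{\widehat F}(U_S)
\end{equation}
to the cartesian cube $\id:A(U_S)\to A(U_S)$. As $\varphi$ was arbitrary, \eqref{eq.ZZ} is $(n(j-1)-1)$-cartesian by (C3).

The same argument applies to any non-empty subcollection of the disks. Since $j\ge2$, it shows that the restriction of \eqref{eq.ZZ} to the subsets of any non-empty $T\subset\un n$ is $0$-cartesian. For $T=\emptyset$ both sides are contractible. Finally, the source of \eqref{eq.ZZ} is $n(j-1)$-cartesian by Lemma~\ref{lem.collar}. Lemma~\ref{lem.transfer} now shows that the target is $n(j-1)$-cartesian.
\end{proof}

\section{Proofs of the main results}

\subsection{Cells become handles}

\begin{proof}[Proof of Theorem~\ref{thm.embedding}]
Suppose first that $r$ is finite. Let $\xi$ be the vector bundle on $K$ classified by $K\to|F|\to BO(d)$.

We begin with the $1$-skeleton $K^1$. Build a manifold $M_1\simeq K^1$ with a $0$-handle for each vertex and a $1$-handle for each edge, twisting the $1$-handles so that $w_1(M_1)=w_1(\xi)$. Vector bundles of rank $d$ over a graph are classified by $w_1$, so $f|_{K^1}$ lifts to a point of $\map_{/BO(d)}(M_1,|F|)\simeq T_1F(M_1)$. Put $q=\min(1,k)$. Then $\lambda(s,q)\ge d-1-2q\ge0$ for all $s\ge1$, so this point lifts to $F(M_1)$ by Proposition~\ref{prop.tower}(a).

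Now add the remaining cells in order of dimension. Suppose that $M$ and $e\in F(M)$ satisfy the conclusion for a subcomplex $K'$ with $K^{j-1}\subset K'\subsetneq K^j$, where $2\le j\le k$. The inclusion $K'\subset K$ is $(j-1)$-connected, and $j-1\ge\max(1,2j-d+1)$. By the hypothesis on $f$, the map $|e|$ is therefore $\max(1,2j-d+1)$-connected. Also $\lambda(r,j)\ge\lambda(r,k)\ge-1$. The next $j$-cell defines a square \eqref{eq.cell}, so we are in Set-up~\ref{setup}.

Proposition~\ref{prop.attach} provides a $j$-handle and an extension of $e$ over it. The homotopy of squares extends the equivalence $K'\simeq M$ to an equivalence $K'\cup D^j\simeq M_\varphi$ over $|F|$. This completes the induction.

If $r=\infty$, choose a finite $s$ with $\lambda(s,k)\ge0$. The finite case gives $M$ and a point of $T_sF(M)$. By Proposition~\ref{prop.tower}(a), that point lifts through the whole tower, and so lifts to $F(M)$.
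\end{proof}

\subsection{The bound on handle dimension}

\begin{prop}\label{prop.sharp}
For every $d\ge3$, the manifold $M=S^{d-2}\times D^2$ has a self-embedding that is a homotopy equivalence but not an isotopy equivalence.
\end{prop}

\begin{proof}
Embed $M$ in $S^d$ in the standard way, with closed complement $D^{d-1}\times S^1$. Inside a small ball, tie into the core of $M$ a knot with non-abelian group, such as the $(d-3)$-fold spin of the trefoil. The resulting sphere $\Sigma$ is homotopic in $M$ to the core. Its normal bundle is trivial, since it has codimension two in $S^d$. So a tubular neighborhood of $\Sigma$ is an embedding $f:M\to\intr M$ that is a homotopy equivalence.

For an embedding $g:M\to\intr M$, put $X_g=M\setminus\intr g(M)$. If $g$ is isotopic to the identity, then $X_g\cong\del M\times[0,1]$ by isotopy extension. Suppose that $f$ has an inverse $g$ up to isotopy, and consider
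\[
X_f\subset X_{fg}\subset X_{fgf}=X_f\cup f(X_{gf}).
\]
The composite is a homotopy equivalence, because $X_{gf}$ is a product cobordism. Hence $\pi_1X_f$ injects into $\pi_1X_{fg}\cong\pi_1(S^{d-2}\times S^1)$, and is abelian. But $\pi_1(\del M)\to\pi_1(D^{d-1}\times S^1)$ is surjective, so $\pi_1X_f$ surjects onto $\pi_1(S^d\setminus\Sigma)$ by van Kampen's theorem. This is a contradiction.
\end{proof}

\subsection{The equivalence (proof of Theorems~\ref{thm.main} and~\ref{thm.finite})}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $k\le d-3$. The functor is fully faithful by Proposition~\ref{prop.tower}(b). Given $F\in\conf_{d,\infty}^{\le k}$, apply Theorem~\ref{thm.embedding} to an equivalence $K\to|F|$ from a finite complex of dimension $\le k$. We obtain $M\in\mfld_d^{\le k}$ and a map $E_M\to F$ that is an equivalence on underlying spaces. It is an equivalence by Lemma~\ref{lem.disks}(c).

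Let $k\ge d-2$. The embedding in Proposition~\ref{prop.sharp} is a non-invertible morphism of $\mfld_d^{\le k}$, and \eqref{eq.main} inverts it by Lemma~\ref{lem.disks}(c). So \eqref{eq.main} is not fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.finite}]
Part (a) is Proposition~\ref{prop.tower}(b). Part (b) follows from Theorem~\ref{thm.embedding} and Lemma~\ref{lem.disks}(c), as above. For (c), suppose that $E_M\simeq E_{M'}$ as systems of order $r$. By (a), this equivalence is induced by an embedding $M\to M'$, which must be a homotopy equivalence. By Lemma~\ref{lem.disks}(c) the embedding induces an equivalence of systems of infinite order. By Theorem~\ref{thm.main} it is an isotopy equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.criterion}]
A manifold gives systems of all orders. Conversely, the inequality $\lambda(r,k)\ge-1$ reads $r(d-k-2)\ge k-2$. So a system of the stated order on $(K,\xi)$ is of the form $E_M$ by Theorem~\ref{thm.finite}(b), and $M$ supplies the extension to infinite order.
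\end{proof}

\subsection{Recovering thickened manifolds}\label{sec.stable}

Finally we deduce \eqref{eq.tanaka} from the case $r=1$ of Theorem~\ref{thm.finite}. Here $\lambda(1,k)=d-2k-1$, and \eqref{eq.main} sends a manifold to the classifying map of its tangent bundle. Recall that $BO(d)\to BO$ is $d$-connected.

Let $X$ and $Y$ be compact $m$-manifolds, and let $n\ge3$. Their $n$-fold thickenings lie in $\mfld_{m+n}^{\le m}$. In the composite
\[
\emb(X\times[-1,1]^n,Y\times[-1,1]^n)\to\map_{/BO(m+n)}(X,Y)\to\map_{/BO}(X,Y),
\]
the first map is $(n-m-1)$-connected by Theorem~\ref{thm.finite}(a), and the second is $(n-1)$-connected by obstruction theory. Letting $n\to\infty$ shows that \eqref{eq.tanaka} is fully faithful. If $K$ is a finite $k$-complex over $BO$, then its structure map lifts to $BO(d)$ for $d=\max(2k,k+3)$, and Theorem~\ref{thm.finite}(b) realizes the lift by a manifold. So \eqref{eq.tanaka} is essentially surjective.

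\end{document}
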